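\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\def\Spec{\operatorname{Spec}}
\def\Hom{\operatorname{Hom}}
\def\Tor{\operatorname{Tor}}
\def\pb{\operatorname{pb}}
\def\cX{\mathcal{X}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\GG{\mathbb{G}}
\def\BB{\mathbf{B}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Cocycles and fpqc descent for algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Suppose that $A \to B$ is a faithfully flat map of commutative rings
and that $\cX$ is an algebraic stack. A descent datum in $\cX$ is an
object of $\cX(B)$, together with an isomorphism between its two images
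in $\cX(B \otimes_{A} B)$ which satisfies the cocycle identity over
$B \otimes_{A} B \otimes_{A} B$. Equivalently, it is a diagram
\begin{equation*}
\Spec A \leftarrow \check{C}(B) \to \cX,
\end{equation*}
where $\check{C}(B)$ is the \v{C}ech groupoid of the covering. The
datum is effective if it comes from an object of $\cX(A)$. This always
happens when $B$ is finitely presented over $A$. Dropping that
condition leads to two foundational questions:
\begin{itemize}
\item[1)] Is every algebraic stack a stack for the fpqc topology?
\item[2)] Is every fpqc descent datum of algebraic spaces effective?
\end{itemize}
Algebraic spaces and stacks are understood here in the sense of the
Stacks Project \cite{St}, so that no separation axioms are imposed. One
cannot simply pass to the limit from the finitely presented case,
because a flat algebra need not be a filtered colimit of finitely
presented flat algebras \cite[0ATE]{St}.

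Several positive results are known. Gabber showed that every algebraic
space is an fpqc sheaf \cite[0APL]{St}. An algebraic stack is an fpqc
stack if its diagonal is quasi-affine \cite[Cor.~10.7]{LMB}, or just
ind-quasi-affine \cite[0GRH]{St}. Hall and Rydh, who point out that only
fppf descent is known in general, used Tannaka duality to prove
effectivity when $\cX$ is quasi-separated with affine stabilizers, $A$
is excellent and $B$ is noetherian \cite[Cor.~1.4]{HR1}. Extending work
of Moret-Bailly \cite{MB}, they also proved gluing theorems for the
special coverings which arise from flat Mayer--Vietoris squares over
G-rings \cite[Thms.~A, B]{HR2}.

We show that both questions have negative answers. The smooth algebraic
stack $\BB(\GG_{a}/\ZZ)$ over $\QQ$ is not an fpqc stack, and there is
an fpqc torsor under $\GG_{a}/\ZZ$ which is not an algebraic space
(Theorem \ref{th no}). Descent can fail even for the completion of a
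regular local ring of dimension two. The diagonal of
$\BB(\GG_{a}/\ZZ)$ is quasi-compact but not quasi-separated, so this
stack lies outside the narrower conventions of \cite{LMB}.

We also show that the failure is confined to non-excellent bases.
\emph{Every} algebraic stack satisfies descent for \emph{every} fpqc
covering of a scheme which is locally the spectrum of a G-ring. Over
such a scheme, descent is effective for all algebraic spaces which are
locally of finite presentation (Theorem \ref{th yes}). This removes both
hypotheses on $\cX$, and the hypothesis on $B$, from the result of
\cite{HR1}. Over an arbitrary noetherian local ring, all failure of
descent for algebraic stacks comes from the map to the completion
(Corollary \ref{cor local}).

Our notation follows Jardine's theory of cocycle categories \cite{J}.
There, a cocycle is a span whose left leg is a weak equivalence, only
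its path component in the category of spans matters, and a cocycle is
turned into a torsor by pulling back a universal covering. In Section 1
we pull back a smooth atlas of $\cX$ in the same way. This gives a sheaf
which is an algebraic space exactly when the cocycle is effective.

Section 2 contains the counterexample. It is given by an explicit
formula, over a finite extension of a ring of Nagata \cite{N}. Its
source is a loop in the punctured spectrum of the completion which is
not present before completing, and this observation also produces
examples in positive characteristic (Theorem \ref{th loop}). In Section
3 we pass to a large
complete covering, and prove that formal points algebraize (Theorem
\ref{th formal}). The descent theorem follows in Section 4, by Artin's
criterion.

\section{Cocycles}

A \emph{sheaf} is a functor on schemes over some base which satisfies
the sheaf condition for fpqc coverings. We never form associated sheaves
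for that topology. Base change is indicated by a subscript. Gabber's
theorem that algebraic spaces are sheaves will be used freely.

Suppose that $S$ is a scheme and that $\cX$ is an algebraic stack. A
\emph{covering sieve} is a subfunctor $Z \subset S$ which contains the
members of some fpqc covering of $S$. A \emph{cocycle} is a diagram
\begin{equation*}
S \leftarrow Z \xrightarrow{\xi} \cX
\end{equation*}
in which $Z$ is a covering sieve. A morphism $(Z,\xi) \to (Z',\xi')$
consists of an inclusion $Z \subset Z'$ and an isomorphism
$\xi'\vert_{Z} \cong \xi$. Write $H(S,\cX)$ for the resulting category.
This is the version of the cocycle category of \cite{J} that we need.
The \v{C}ech groupoid of a covering is equivalent to the sieve which the
covering generates, so a cocycle on that sieve is just a descent datum.

A cocycle is \emph{effective} if it is isomorphic to the restriction of
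an object of $\cX(S)$. The isomorphism functors of $\cX$ are algebraic
spaces, and hence are sheaves. The restriction functor
\begin{equation}\label{eq ff}
\Hom(Z',\cX) \to \Hom(Z,\cX)
\end{equation}
is therefore fully faithful for all covering sieves $Z \subset Z'$. It
follows that two cocycles are in the same path component if and only if
they are isomorphic on the intersection of their sieves. In particular
the function
\begin{equation*}
\pi_{0}\cX(S) \to \pi_{0}H(S,\cX)
\end{equation*}
is injective. It is bijective precisely when $\cX$ satisfies descent for
all fpqc coverings of $S$.

Choose a smooth surjection $W \to \cX$ with $W$ a scheme. For a cocycle
$(Z,\xi)$ and an $S$-scheme $T$, let $\pb(\xi)(T)$ be the set of pairs
$(w,\alpha)$, where $w \in W(T)$ and $\alpha$ is an isomorphism between
the maps $Z_{T} \to \cX$ which are defined by $w$ and by $\xi$. The
functor $\pb(\xi)$ is a sheaf, because $W$ and the isomorphism functors
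of $\cX$ are sheaves. If $T \to S$ belongs to $Z$, then
\begin{equation}\label{eq pb}
\pb(\xi)_{T} \cong W \times_{\cX} T,
\end{equation}
which is a smooth and surjective algebraic space over $T$.

Say that a sheaf $X$ over $S$ is \emph{locally algebraic} if there is an
fpqc covering $\{S_{i} \to S\}$ such that each $X_{S_{i}}$ is an
algebraic space locally of finite presentation over $S_{i}$. Sheaves
glue, so that descent data for such algebraic spaces define locally
algebraic sheaves. A datum is effective when the corresponding sheaf is
an algebraic space. The sheaf $\pb(\xi)$ is locally algebraic, by
(\ref{eq pb}).

\begin{example}\label{ex BG}
Suppose that $A \to B$ is faithfully flat, and that $G$ is a smooth
commutative group algebraic space over $A$. The stack $\BB G$ of fppf
$G$-torsors is algebraic, with smooth atlas $\Spec A \to \BB G$. Use
numerical subscripts for the maps between tensor powers of $B$ over $A$.
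An element $\gamma \in G(B \otimes_{A} B)$ with
$\gamma_{13} = \gamma_{12} + \gamma_{23}$ is a descent datum on the
trivial torsor over $B$. The sheaf $\pb(\gamma)$ is the corresponding
fpqc torsor, as in \cite[\S 2.1]{J}.

If $A$ is strictly henselian, then every object of $\BB G(A)$ is
trivial, being smooth and surjective over $A$. In that case $\gamma$ is
effective if and only if $\gamma = g_{1} - g_{2}$ for some $g \in G(B)$.
\end{example}

\begin{lemma}\label{lem pb}
A cocycle $\xi$ is effective if and only if $\pb(\xi)$ is an algebraic
space.
\end{lemma}

\begin{proof}
If $\xi$ extends to $S$, then $\pb(\xi) \cong W \times_{\cX} S$ by the
full faithfulness of (\ref{eq ff}).

Suppose that $\pb(\xi)$ is an algebraic space. It is smooth and
surjective over $S$ by (\ref{eq pb}), since these properties are fpqc
local on the base. It therefore has sections over the members $S_{i}$ of
an \'etale covering. These give objects of $\cX(S_{i})$ which extend the
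restrictions of $\xi$. By full faithfulness, the objects carry an
\'etale descent datum which is compatible with their identifications
with $\xi$. Both the objects and the identifications glue, because $\cX$
is an \'etale stack.
\end{proof}

\section{Torsors which do not descend}

\subsection{Nagata's ring}

The following ring is that of \cite[Appendix, Example 7]{N}. We verify
the properties that we need by the flatness method of \cite{HRW}.

Define elements of $\CC[[x,y]]$ by
\begin{equation*}
w = e^{x}-1, \qquad t = y + w, \qquad z = t^{2}, \qquad
z_{n} = \frac{z - (y+w_{n})^{2}}{x^{n}} \quad (n \geq 1),
\end{equation*}
where $w_{n}$ is the Taylor polynomial of $w$ of degree $n$. Write $P$
for the subring $\CC[x,y,z_{1},z_{2},\dots]$, and observe that
$z \in (x,y)P$. The difference $z_{n} - xz_{n+1}$ lies in $x\CC[x,y]$,
so that $z_{n} \in xP$. Thus
\begin{equation}\label{eq P}
P/xP = \CC[y] \qquad \text{and} \qquad P[1/x] = \CC[x^{\pm 1},y,z].
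\end{equation}
The elements $x,y,z$ are algebraically independent, since $w$ is
transcendental over $\CC(x)$.

\begin{lemma}\label{lem nagata}
The ring $P_{(x,y)}$ is a regular noetherian local ring with completion
$\CC[[x,y]]$.
\end{lemma}

\begin{proof}
Set $M = \CC[[x,y]]$. Then $M/xM = \CC[[y]]$ is flat over $P/xP$. The
map $P[1/x] \to M[1/x]$ is the composite
\begin{equation*}
\CC[x^{\pm 1},y,z] \to \CC[x^{\pm 1},y,t] = \CC[x^{\pm 1},w][y]
\to \CC((x))[y] \to M[1/x].
\end{equation*}
The first map is finite free, the second is a base change of the
inclusion of a domain in a field, and the third is a localization of the
flat map $\CC[[x]][y] \to M$. The composite is therefore flat.

Since $x$ is a nonzerodivisor in $P$ and in $M$, the groups
$\Tor_{i}^{P}(M,N)$ with $i > 0$ vanish if $xN=0$, and hence if $N$ is
$x$-power torsion. They also vanish if $N$ is a $P[1/x]$-module. The map
$N \to N[1/x]$ always has $x$-power torsion kernel and cokernel, so $M$
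is flat over $P$.

It follows that $P_{(x,y)} \to M$ is faithfully flat, and that
$P_{(x,y)}$ is noetherian. Both rings have residue field $\CC$ and
maximal ideal generated by $x,y$, so they have the same completion.
\end{proof}

Let $R$ be the henselization of $P_{(x,y)}$. This is a strictly
henselian regular local ring of dimension two, with completion
$\hat{R} = \CC[[x,y]] = \CC[[x,t]]$. Set
\begin{equation*}
A = R[u,v]/(u^{2} - z,\ v^{2} - x^{2} - z).
\end{equation*}
The ring $A$ is finite free over $R$, and is a strictly henselian
noetherian local ring. Its completion is
\begin{equation*}
B = A \otimes_{R} \hat{R}
= \CC[[x,t]][u,v]/(u^{2}-t^{2},\ v^{2}-x^{2}-t^{2}).
\end{equation*}
The element $ux$ is a nonzerodivisor in $A$, and hence in all flat
$A$-algebras.

By (\ref{eq P}), the ring $A[1/x]$ is a filtered colimit of \'etale
algebras over the smooth $\CC$-algebra
$\CC[x^{\pm 1},y,u,v]/(v^{2}-x^{2}-u^{2})$. It is therefore normal.
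Every \'etale $\ZZ$-torsor on a normal noetherian scheme is trivial
\cite[IX.3.6]{SGA}, so that
\begin{equation}\label{eq H1}
H^{1}_{et}(\Spec A[1/x],\ZZ) = 0.
\end{equation}

\subsection{The cocycle}

The group $\ZZ$ acts freely by translation on the additive group
$\GG_{a}$ over $\QQ$. The \'etale quotient $G = \GG_{a}/\ZZ$ is thus a
smooth commutative group algebraic space.

If $D$ is a $\QQ$-algebra, then the kernel of $D \to G(D)$ consists of
the locally constant integer-valued functions on $\Spec D$. By the
Chinese remainder theorem, these are the elements of $D$ which satisfy
an equation $\prod_{|n| \leq N}(f - n) = 0$ for some $N$.

\begin{lemma}\label{lem inj}
Suppose that $h$ is a nonzerodivisor in a $\QQ$-algebra $D$. Then the
map $G(D) \to G(D[1/h])$ is injective. An element of $G(D[1/h])$ which
extends \'etale locally on $\Spec D$ belongs to $G(D)$.
\end{lemma}

\begin{proof}
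The hypothesis is preserved by \'etale base change, so we may assume
that a given element of the kernel is represented by some $f \in D$. An
equation $\prod_{|n| \leq N}(f-n) = 0$ holds in $D[1/h]$, and hence in
$D$. This proves injectivity. It follows that local extensions agree on
overlaps, and so they glue.
\end{proof}

Set $C = B \otimes_{A} B$, and consider the functions
\begin{equation*}
\sigma = \frac{tv}{ux} \in B[1/ux], \qquad
\gamma = \sigma_{1} - \sigma_{2} = \frac{(t_{1}-t_{2})v}{ux} \in C[1/ux].
\end{equation*}
We use the same names for their classes modulo $\ZZ$.

\begin{lemma}\label{lem cocycle}
The class of $\sigma$ belongs to $G(B[1/x])$. The class of $\gamma$
belongs to $G(C)$, and satisfies $\gamma_{13} = \gamma_{12}+\gamma_{23}$.
\end{lemma}

\begin{proof}
The scheme $\Spec B[1/x]$ is covered by the two open sets on which
$v + x$ and $v - x$ are invertible. Since $(v-x)(v+x) = u^{2}$, on these
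sets we have
\begin{equation*}
\sigma = \pm\frac{t}{u} + \frac{tu}{x(v \pm x)}.
\end{equation*}
The first summand has square $1$, so its class is zero, and the second
summand is regular. Lemma \ref{lem inj} gives the first claim. It also
follows that $\gamma \in G(C[1/x])$.

We must extend $\gamma$ across the closed subset $x=0$. The element $t$
is congruent modulo $x^{3}B$ to $y + w_{2} \in A$, so that
$t_{1}-t_{2} = 2x^{3}\theta$ for some $\theta \in C$. Set
$\tau = x^{2}\theta$. Then
\begin{equation*}
t_{1}-t_{2} = 2x\tau \qquad \text{and} \qquad \gamma = 2\tau v/u.
\end{equation*}
The equations $t_{1}^{2} = u^{2} = t_{2}^{2}$ imply that
$\tau(t_{1}+t_{2}) = 0$, and therefore that $\tau t_{1} = x\tau^{2}$.
Thus $\tau u^{2} = \tau t_{1}^{2} = x^{2}\tau^{3}$. Together with
$v^{2} = x^{2}+u^{2}$, this gives the relations
\begin{equation}\label{eq rel}
\tau^{3} = \theta u^{2}, \qquad
\tau^{3}v^{2} = \tau u^{2}(1+\tau^{2}).
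\end{equation}

Let $C'$ be obtained from $C$ by adjoining a square root $\rho$ of
$1+\tau^{2}$ and inverting $\rho(1+\rho)$. The map
$\Spec C' \to \Spec C$ is \'etale. Its image contains the locus $x=0$,
because $\tau$ vanishes there and we can take $\rho = 1$. Put
$\varepsilon = \tau v/(u\rho) \in C'[1/ux]$. By (\ref{eq rel}),
\begin{equation*}
\varepsilon^{3} = \frac{\tau u^{2}\rho^{2}v}{u^{3}\rho^{3}} = \varepsilon,
\end{equation*}
so the class of $\varepsilon$ is zero. At the same time,
\begin{equation*}
\gamma - 2\varepsilon = 2\varepsilon(\rho - 1)
= \frac{2\tau^{3}v}{u\rho(1+\rho)}
= \frac{2\theta uv}{\rho(1+\rho)}
\end{equation*}
is an element of $C'$. Hence $\gamma \in G(C)$, by Lemma \ref{lem inj}.

The cocycle identity holds after inverting $ux$, since
$\gamma = \sigma_{1}-\sigma_{2}$ there. It therefore holds in
$G(B \otimes_{A} B \otimes_{A} B)$, by the same lemma.
\end{proof}

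We now have a cocycle
$\Spec A \leftarrow \check{C}(B) \xrightarrow{\gamma} \BB G$.

\begin{theorem}\label{th no}
The cocycle $\gamma$ is not effective. Consequently:
\begin{itemize}
\item[1)] The smooth algebraic stack $\BB(\GG_{a}/\ZZ)$ over $\QQ$ is
not a stack for the fpqc topology.
\item[2)] There is a sheaf $X$ over $A$ which is not an algebraic space,
although $X_{B}$ is a smooth algebraic space over $B$.
\item[3)] There is a smooth algebraic stack over the regular local ring
$R$ which does not satisfy descent for $R \to \hat{R}$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that $\gamma$ is effective. Then $\gamma = g_{1}-g_{2}$ for some
$g \in G(B)$, by Example \ref{ex BG}. The ring $B$ is strictly
henselian, so $g$ lifts to an element $b \in B$. The section
$\sigma - g \in G(B[1/x])$ has equal images in $G(C[1/x])$, and so it
descends to $G(A[1/x])$. It then lifts to an element $a \in A[1/x]$, by
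(\ref{eq H1}). Thus $f = a+b$ is an element of $B[1/x]$ such that
$f - \sigma$ is a locally constant integer-valued function on
$\Spec B[1/ux]$.

The ring $Q = \CC[[x,t]][v]/(v^{2}-x^{2}-t^{2})$ is a domain, since
$x^{2}+t^{2}$ is not a square in the normal domain $\CC[[x,t]]$. Let
$\pi_{+},\pi_{-}: B \to Q$ be the maps which send $u$ to $t$ and to
$-t$, respectively. There are integers $n_{+},n_{-}$ such that
\begin{equation*}
\pi_{\pm}(f) = \pm\frac{v}{x} + n_{\pm}
\end{equation*}
in $Q[1/tx]$, and hence in $Q[1/x]$. The maps $\pi_{+}$ and $\pi_{-}$
agree modulo $t$. It follows that $2v/x = n_{-}-n_{+}$ in the ring
\begin{equation*}
Q[1/x]/(t) = \CC((x))[v]/(v^{2}-x^{2}).
\end{equation*}
This is impossible, because $1$ and $v$ form a basis of this ring over
$\CC((x))$.

This proves that $\gamma$ is not effective, and gives 1). For 2), take
$X = \pb(\gamma)$. Then $X_{B} \cong G_{B}$, while $X$ is not an
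algebraic space by Lemma \ref{lem pb}.

For 3), let $G'$ be the Weil restriction of $G_{A}$ along the finite
free map $R \to A$, so that $G'(D) = G(A \otimes_{R} D)$. This is an
algebraic space \cite[05YF]{St}. It is limit preserving and formally
smooth because $G$ is, and so it is smooth. The \v{C}ech complex of $G'$
for $R \to \hat{R}$ is that of $G$ for $A \to B$. Example \ref{ex BG}
shows that $\gamma$ defines a non-effective cocycle in $\BB G'$.
\end{proof}

\subsection{Punctured spectra}

The scheme $\Spec B$ above consists of two quadric cones, glued along a
pair of lines. Removing the closed point separates the two lines and
creates a loop. We now show that a loop of this kind always obstructs
descent.

For the rest of this section, $A$ is any strictly henselian normal
noetherian local ring. Write $S = \Spec A$ and $S' = \Spec \hat{A}$, and
let $U \subset S$ and $U' \subset S'$ be the punctured spectra. Powers
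of $S'$ and $U'$ are taken over $S$. We need two known results.
\begin{itemize}
\item[a)] Every finite $\hat{A}$-module which is locally free on $U'$ is
extended from a finite $A$-module \cite[Th.~3]{E}. In particular, every
line bundle on $U'$ comes from $U$.
\item[b)] For every algebraic space $Y$ over $S$ and every $n \geq 2$,
restriction to $U'^{n}$ and to the diagonal defines a bijection
\begin{equation*}
Y(S'^{n}) \xrightarrow{\cong} Y(U'^{n}) \times_{Y(U')} Y(S').
\end{equation*}
Indeed, these two maps to $S'^{n}$ form a tor-independent
Mayer--Vietoris square \cite[\S 2.5]{MB}, \cite[\S 3]{HR2}, which is a
pushout of algebraic spaces by \cite[Thm.~E]{HR2}.
\end{itemize}

Suppose that $q \in A$ is a unit whose residue class is not a root of
unity. All $q^{n}-1$ with $n \neq 0$ are units, so that
$G_{q} = \GG_{m}/q^{\ZZ}$ is a smooth group algebraic space over $A$.

\begin{theorem}\label{th loop}
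Suppose that $H^{1}_{et}(U',\ZZ) \neq 0$. Then $\BB G_{q}$ does not
satisfy descent for $A \to \hat{A}$.
\end{theorem}

\begin{proof}
Let $N$ be a non-trivial $\ZZ$-torsor on $U'$. By a), the
$\GG_{m}$-torsor induced from $N$ by $n \mapsto q^{n}$ is the pullback
of a torsor $M$ on $U$. The quotient $\bar{M} = M/q^{\ZZ}$ is a
$G_{q}$-torsor on $U$. The map $N \to M_{U'}$ defines a section
$\sigma \in \bar{M}(U')$, and $N$ is the pullback along $\sigma$ of the
$\ZZ$-torsor $M \to \bar{M}$.

The ratio $\sigma_{1}/\sigma_{2} \in G_{q}(U'^{2})$ is trivial on the
diagonal. By b), it extends to an element $\gamma \in G_{q}(S'^{2})$
which is trivial on the diagonal. The case $n=3$ of b) shows that
$\gamma$ is a cocycle.

If $\gamma$ is effective, then $\gamma = g_{1}/g_{2}$, where
$g \in G_{q}(S')$ is the class of a unit of $\hat{A}$. The section
$g^{-1}\sigma$ descends to $U$. Multiplication by the unit identifies
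the pullbacks of $M \to \bar{M}$ along $g^{-1}\sigma$ and $\sigma$, so
$N$ comes from a $\ZZ$-torsor on $U$. That torsor is trivial since $U$
is normal, which is a contradiction.
\end{proof}

\begin{example}
Let $k$ be an algebraically closed field which is not algebraic over a
finite field, and set $T = k[[x,y,z]]/(xyz)$. A theorem of Heitmann
\cite{He} implies that a complete noetherian local ring which contains a
field and has depth at least two is the completion of a noetherian local
unique factorization domain. Apply this to $T$, and let $A$ be the
henselization of the resulting domain. Then $A$ is normal and strictly
henselian, $\hat{A} \cong T$, and $A$ contains a suitable unit $q$.

The scheme $U'$ is covered by the three open sets on which $x$, $y$ and
$z$ are invertible. These sets and their pairwise intersections are
non-empty and connected, and the triple intersection is empty. Thus
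$H^{1}_{et}(U',\ZZ) \neq 0$. Theorem \ref{th loop} therefore gives
counterexamples in every characteristic.
\end{example}

\begin{remark}
The last paragraph of the proof of Theorem \ref{th loop} also shows that
$\bar{M}$ and the trivial torsor on $S'$ cannot be glued along $\sigma$
to an object of $\BB G_{q}(S)$. The flat Mayer--Vietoris square formed
by $U \to S \leftarrow S'$ is then not a pushout of algebraic stacks. In
particular, the G-ring hypothesis in \cite[Thm.~A]{HR2} cannot be
replaced by a noetherian hypothesis.
\end{remark}

\section{Complete local rings}

\begin{theorem}\label{th formal}
Suppose that $(A,\m)$ is a complete noetherian local ring, and that $X$
is a locally algebraic sheaf over $A$. Then the function
\begin{equation*}
X(A) \to \varprojlim_{n} X(A/\m^{n})
\end{equation*}
is surjective.
\end{theorem}

A formal point is easily algebraized over a suitable complete covering
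$B$. The difficulty is that its two pullbacks are only known to agree on
the completion of $B \otimes_{A} B$. Three lemmas bridge this gap. The
first of them is a form of the Mittag-Leffler property of Raynaud and
Gruson \cite{RG}.

A \emph{generic point} of a scheme will mean a generic point of one of
its irreducible components. Recall that a monomorphism of schemes
induces isomorphisms of residue fields, and that it is separated and
locally quasi-finite if it is locally of finite type. If it is, in
addition, a universal homeomorphism, then it is proper and hence a
closed immersion.

\begin{lemma}\label{lem pure}
Suppose that $(A,\m)$ is a complete noetherian local ring, and that $B$
is the $\m$-adic completion of a flat $A$-algebra $B_{0}$. Then $B$ is
flat over $A$, and $B/\m^{n}B = B_{0}/\m^{n}B_{0}$ for all $n$. If
$\hat{C}$ is the $\m$-adic completion of $C = B \otimes_{A} B$, then the
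map
\begin{equation*}
C \otimes_{A} F \to \hat{C} \otimes_{A} F
\end{equation*}
is injective for every $A$-module $F$.
\end{lemma}

\begin{lemma}\label{lem constant}
Suppose that $Y$ is an algebraic space which is locally of finite type
over an algebraically closed field $\Omega$, and that $f: Z \to Y$ is a
morphism from an $\Omega$-scheme. Suppose that the image of the map
\begin{equation*}
Z \times_{Y} Z \to Z \times_{\Omega} Z
\end{equation*}
contains all generic points. Then this map is a surjective closed
immersion.
\end{lemma}

\begin{lemma}\label{lem iso}
Suppose that $C$ is a flat algebra over a noetherian ring $A$, and that
$j: E \to \Spec C$ is a monomorphism of schemes which is locally of
finite presentation. Suppose that $j$ becomes an isomorphism over
$A_{\p}/\p^{n}A_{\p}$ for all primes $\p$ of $A$ and all $n \geq 1$.
Then $j$ is an isomorphism.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th formal}]
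Let $a_{n} \in X(A/\m^{n})$ be a compatible family. Choose a faithfully
flat $A$-algebra over which $X$ is an algebraic space locally of finite
presentation. Replace it by its strict henselization at a prime over
$\m$, and then by the $\m$-adic completion $B$ of that ring. By Lemma
\ref{lem pure}, the algebra $B$ is faithfully flat and $\m$-adically
complete, and $B/\m B$ is a strictly henselian local ring.

The map $\Spec B/\m B \to X_{B}$ which is defined by $a_{1}$ lifts to
some affine scheme $V$ \'etale over $X_{B}$. This lift extends uniquely
to compatible lifts of all $a_{n}$, and these define a $B$-point of $V$.
We obtain an element $b \in X(B)$ which agrees with $a_{n}$ over
$B/\m^{n}B$ for all $n$. It suffices to prove that $b_{1} = b_{2}$ in
$X(C)$, where $C = B \otimes_{A} B$. Indeed, $b$ then descends to an
element of $X(A)$, which restricts to each $a_{n}$ because $X$ is a
sheaf.

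Let $j: E \to \Spec C$ be the equalizer of $b_{1}$ and $b_{2}$. This is
a base change of the diagonal of the algebraic space $X_{C}$, so it is a
monomorphism of schemes which is locally of finite presentation.

We claim that $\Spec \hat{C} \to \Spec C$ factors through $E$. All
schemes $\Spec C/\m^{n}C$ map to $E$, compatibly, and their common image
lies in a quasi-compact open subscheme $E_{0}$. This subscheme is
quasi-affine, by Zariski's main theorem. Passing to the limit gives a
map $\Spec \hat{C} \to \Spec \Gamma(E_{0},\mathcal{O})$ over $C$. The
preimage of $E_{0}$ is open and contains $\Spec C/\m C$, which contains
all closed points of $\Spec \hat{C}$. The claim follows.

Let $\p$ be a prime of $A$. Choose a map from $B$ to an algebraically
closed field $\Omega$, with kernel lying over $\p$. Then $X_{\Omega}$ is
an algebraic space locally of finite type over $\Omega$. The element $b$
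defines a map $Z = \Spec(B \otimes_{A} \Omega) \to X_{\Omega}$, and
$j_{\Omega}$ is the map
\begin{equation*}
Z \times_{X_{\Omega}} Z \to Z \times_{\Omega} Z
= \Spec(C \otimes_{A} \Omega).
\end{equation*}
The ring map $C \otimes_{A} \Omega \to \hat{C} \otimes_{A} \Omega$ is
injective by Lemma \ref{lem pure}, so every minimal prime of its source
is the contraction of a prime of its target. By the claim, the image of
$j_{\Omega}$ contains all generic points. Thus $j_{\Omega}$ is a
surjective closed immersion, by Lemma \ref{lem constant}.

By descent, the same is true of the base change of $j$ to the residue
field at $\p$. If $L = A_{\p}/\p^{n}A_{\p}$, it follows that $j_{L}$ is
a universal homeomorphism, and is therefore a closed immersion. Its
ideal maps to zero in $\hat{C} \otimes_{A} L$ by the claim, and so it is
zero by Lemma \ref{lem pure}. Each $j_{L}$ is thus an isomorphism, and
$j$ is an isomorphism by Lemma \ref{lem iso}.
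\end{proof}

\begin{proof}[Proof of Lemma \ref{lem pure}]
Choose elements of $B_{0}$, indexed by a set $I$, which lift a basis of
$B_{0}/\m B_{0}$. By flatness they form a basis of $B_{0}/\m^{n}B_{0}$
over $A/\m^{n}$ for each $n$. For a finite $A$-module $F$, let
$c(F) \subset F^{I}$ be the module of families which tend to zero in the
$\m$-adic topology. Since $A$ is complete, $B \cong c(A)$ as an
$A$-module.

The functor $c$ is exact on finite modules, by the Artin--Rees lemma.
Choosing a finite presentation of $F$ shows that
$B \otimes_{A} F \cong c(F)$. This proves the first two assertions. It
also shows that the natural map $B \otimes_{A} F \to F^{I}$ is injective
for finite $F$. The same then holds for all $F$, since each tensor comes
from a finite submodule.

Applying this twice gives an embedding
$C \otimes_{A} F \subset F^{I \times I}$. If $F$ is finite, then
$C \otimes_{A} F$ is consequently $\m$-adically separated. Its map to
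its completion factors through $\hat{C} \otimes_{A} F$, so the last
assertion holds for finite $F$. The general case follows by taking
filtered colimits.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem constant}]
We may suppose that $Z$ is non-empty. It is enough to show that the
restriction of $f$ to $Z_{red}$ factors through an $\Omega$-point of
$Y$. The map of the statement is then an isomorphism over
$Z_{red} \times_{\Omega} Z_{red}$, and so it is a universal
homeomorphism as well as a monomorphism locally of finite type. We may
therefore assume that $Z$ is reduced.

Cover $Z$ by affine \'etale $Z$-schemes $Z'$ on which $f$ lifts to a map
$g: Z' \to V$, where $V$ is affine and \'etale over $Y$. Let $\eta$ be a
generic point of $Z'$. Its local ring is a field $K$; write
$F \subset K$ for the residue field of $g(\eta)$. The ring
$K \otimes_{\Omega} K$ is a domain. Its generic point $\zeta$ is a
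generic point of $Z' \times_{\Omega} Z'$, and so it lies over a generic
point of $Z \times_{\Omega} Z$. By hypothesis, the map
$\zeta \to V \times_{\Omega} V$ factors through $V \times_{Y} V$.

The image of $\zeta$ has as residue field the fraction field of
$F \otimes_{\Omega} F$. This field is finite over $F$, because the
projection $V \times_{Y} V \to V$ is \'etale. Comparing transcendence
degrees shows that $F = \Omega$. Every generic point of the closure of
$g(Z')$ is the image of a generic point of $Z'$, since $Z'$ and $V$ are
affine. This closure is therefore a finite set of $\Omega$-points, and
$g$ is locally constant because $Z'$ is reduced.

After refining the covering, $f$ is constant on each member $Z'$, with
value in $Y(\Omega)$. If $Z'$ and $Z''$ are non-empty members, the
hypothesis applied at a generic point of $Z' \times_{\Omega} Z''$ shows
that the two values are equal. Hence $f$ is constant.
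\end{proof}

\begin{proof}[Proof of Lemma \ref{lem iso}]
The map $j$ is surjective. A flat monomorphism which is locally of
finite presentation is an open immersion, so it suffices to show that
$j$ is flat. If it is not, choose a non-flat point $e \in E$ whose image
$\p$ in $\Spec A$ has least possible height.

Let $D$ be the henselization of the local ring of $C$ at $j(e)$. Since
$j$ is separated and locally quasi-finite, the point of $E_{D}$ over the
closed point has an open neighbourhood which is finite over $D$
\cite[18.5.11]{EGA}. A finite monomorphism is a closed immersion. This
neighbourhood therefore has the form $\Spec D/J$, where $J$ is a
finitely generated ideal. We have $J \neq 0$ by the choice of $e$.

The hypothesis on $j$ implies that $J \subset \p^{n}D$ for all $n$. A
point of $\Spec D/J$ outside $V(\p D)$ lies over a prime which is
properly contained in $\p$. The map $D \to D/J$ is flat at such a point,
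so that $J$ vanishes there. The finite module $J/J^{2}$ is thus
supported on $V(\p D)$, and is annihilated by some power $\p^{r}$. Then
\begin{equation*}
\p^{r}J \subset J^{2} \subset \p^{r+1}J,
\end{equation*}
and $\p^{r}J = 0$ by Nakayama's lemma.

Let $N \subset A_{\p}$ be the annihilator of $\p^{r}$. This ideal has
finite length, so $N \cap \p^{n}A_{\p} = 0$ for large $n$. As $D$ is
flat over $A_{\p}$, the annihilator of $\p^{r}$ in $D$ is $ND$, and
\begin{equation*}
J \subset ND \cap \p^{n}D = (N \cap \p^{n}A_{\p})D = 0.
\end{equation*}
This is a contradiction.
\end{proof}

\section{Descent over G-schemes}

A \emph{G-scheme} is a locally noetherian scheme whose local rings have
geometrically regular formal fibres. All excellent schemes are
G-schemes. In particular, so is every scheme which is locally of finite
type over a field, over $\ZZ$, or over a complete noetherian local ring.

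We use Artin's criterion \cite{A} in the form \cite[07Y1]{St}, which has
no separation hypothesis. It says that a sheaf $X$ over a G-scheme $S$
is an algebraic space if the following conditions hold:
\begin{itemize}
\item[1)] the diagonal of $X$ is representable;
\item[2)] $X$ commutes with filtered colimits of rings;
\item[3)] $X$ satisfies the Rim--Schlessinger condition and has finite
dimensional tangent spaces;
\item[4)] every formal point of $X$ over a complete noetherian local
ring, with residue field of finite type over $S$, is effective;
\item[5)] if $U$ is of finite type over $S$ and $U \to X$ is versal at a
finite type point $u$, then it is versal at all finite type points near
$u$.
\end{itemize}
We also use the following standard consequence of 1)--3)
\cite[Artin's Axioms, Section ``Versality'']{St}. If $U \to X$ is versal
at $u$, and $V \to X$ is a map with $V$ of finite type over $S$, then
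$U \times_{X} V \to V$ is smooth at all finite type points over $u$.

\begin{theorem}\label{th yes}
Suppose that $S$ is a G-scheme.
\begin{itemize}
\item[a)] Every locally algebraic sheaf over $S$ is an algebraic space.
\item[b)] Every algebraic stack $\cX$ satisfies descent for all fpqc
coverings of $S$. In other words, there is a bijection
\begin{equation*}
\pi_{0}\cX(S) \cong \pi_{0}H(S,\cX).
\end{equation*}
\end{itemize}
\end{theorem}

\begin{proof}
Statement b) follows from a) and Lemma \ref{lem pb}. Statement a) is
Zariski local, so suppose that $S = \Spec A$. Choose a faithfully flat
$A$-algebra $B$ such that $X_{B}$ is an algebraic space locally of
finite presentation. We verify the five conditions.

The equalizer of two points of $X(T)$ is a sheaf over $T$. Its base
change to $B$ is a scheme which is separated and locally quasi-finite
over $T_{B}$. Such morphisms are ind-quasi-affine, and so they descend
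along fpqc coverings, by another theorem of Gabber \cite[0APK]{St}. This
gives 1).

For every $A$-algebra $D$ there is an equalizer diagram
\begin{equation}\label{eq sheaf}
X(D) \to X(D \otimes_{A} B) \rightrightarrows
X(D \otimes_{A} B \otimes_{A} B).
\end{equation}
The last two terms commute with filtered colimits in $D$, which gives
2). They also preserve fibre products $D_{1} \times_{D_{0}} D_{2}$ in
which $D_{2} \to D_{0}$ is surjective with nilpotent kernel, since flat
base change and algebraic spaces both preserve them. This gives the
Rim--Schlessinger condition.

Suppose that $k$ is a field over $A$ and that $a \in X(k)$. The pullback
of $\Omega_{X_{B}/B}$ to $k \otimes_{A} B$ along $a$ is a finite module
with a descent datum. It descends to a finite dimensional $k$-vector
space, whose dual is the tangent space at $a$ by (\ref{eq sheaf}). This
completes 3). Condition 4) follows from Theorem \ref{th formal}.

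For 5), suppose that $U \to X$ is versal at $u$. If $V$ is of finite
type over $A$ and $V \to X$ is any map, then $U \times_{X} V \to V$ is
smooth at the finite type points over $u$. It is then smooth at all
points over $u$, because the smooth locus is open. By 2), every map from
an affine scheme to $X$ factors through such a $V$, so the conclusion
holds for all affine $V$. Letting $V$ run through an \'etale covering of
$X_{B}$ shows that $U_{B} \to X_{B}$ is smooth at all points over $u$.

Formation of the smooth locus commutes with flat base change. The smooth
locus of $U_{B} \to X_{B}$ thus has equal preimages under the two
projections from $U_{B \otimes_{A} B}$. It is therefore the preimage of
an open neighbourhood $U_{0}$ of $u$. The representable map
$U_{0} \to X$ is smooth by descent, and so it is versal at all finite
type points.
\end{proof}

\begin{example}
Suppose that $G$ is a group algebraic space which is flat and locally of
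finite presentation over a G-scheme $S$. An fpqc $G$-torsor is a locally
algebraic sheaf, and is therefore an algebraic space. It is faithfully
flat and locally of finite presentation over $S$, so it is fppf locally
trivial. This applies to abelian schemes. It also applies to
$\GG_{a}/\ZZ$, for which Theorem \ref{th no} shows that the hypothesis
on $S$ cannot be omitted.
\end{example}

Finally, we can calculate the path components of the cocycle category
over any noetherian local ring.

\begin{corollary}\label{cor local}
Suppose that $A$ is a noetherian local ring and that $\cX$ is an
algebraic stack. Then $\pi_{0}H(\Spec A,\cX)$ is the set of isomorphism
classes of descent data in $\cX$ for $A \to \hat{A}$. In particular,
$\cX$ satisfies descent for all fpqc coverings of $\Spec A$ if and only
if it satisfies descent for $A \to \hat{A}$.
\end{corollary}

\begin{proof}
Write $\hat{Z}$ for the sieve generated by $\Spec \hat{A}$. Given a
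cocycle $(Z,\xi)$, let $Z^{+}$ be the sieve of all maps $T \to \Spec A$
over which $\xi$ becomes effective. The resulting objects of $\cX(T)$
are unique up to unique isomorphism compatible with $\xi$, by the full
faithfulness of (\ref{eq ff}). They therefore define an extension
$\xi^{+}: Z^{+} \to \cX$ of $\xi$.

Since $\Spec \hat{A}$ is a G-scheme, Theorem \ref{th yes} implies that
$\hat{Z} \subset Z^{+}$. There are morphisms of cocycles
\begin{equation*}
(Z,\xi) \to (Z^{+},\xi^{+}) \leftarrow (\hat{Z},\xi^{+}\vert_{\hat{Z}}),
\end{equation*}
so that every path component contains a cocycle on $\hat{Z}$. As was
seen in Section 1, two cocycles on $\hat{Z}$ lie in the same component
if and only if they are isomorphic.
\end{proof}

\end{document}
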